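\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ld}{{}^L}
\newcommand{\co}{\colon}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\gd}{\wh{\mf g}^{*}}
\newcommand{\td}{\wh{\mf t}^{*}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Bun}{Bun}
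\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title[Modular functoriality and singularities]{Modular functoriality and the singularities of the stack of $L$-parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group over a local field of residue characteristic $p$, and let $\ell\neq p$. We prove that an irreducible mod-$\ell$ representation behaves as in characteristic zero unless the stack of $L$-parameters has a non-nilpotent singular codirection over its Fargues--Scholze parameter. It then has finite projective dimension and a unique supercuspidal support, and it produces no congruence between Bernstein components. There is no hypothesis on $G$, $p$ or $\ell$. Away from torsion primes, we show that the semisimple singular codirections bound the growth of Ext groups. For quasi-split $G$ they are exactly those created by the modular functoriality of Treumann--Venkatesh and Feng.
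\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Banal primes}
Let $G$ be a connected reductive group over a non-archimedean local field $E$ with residue field $\F_q$ of characteristic $p$. Let $\ell\ne p$ be a prime and put $k=\ol\F_\ell$. The prime $\ell$ is \emph{banal} if $G(E)$ has no element of order $\ell$. At such primes Vign\'eras showed that smooth representations over $k$ obey the rules found by Bernstein over the complex numbers \cite{Vig96}.

At the other primes these rules fail. Irreducible representations can have infinite projective dimension. Cuspidal representations can be subquotients of parabolic inductions. The supercuspidal support need not be unique \cite{Dud18}. Representations in different Bernstein components can become congruent.

Even at a non-banal prime, however, many representations are well behaved. For $\GL_n$ and its inner forms, M\'inguez--S\'echerre \cite{MS13} isolated a class of \emph{banal representations} by a combinatorial condition on the cuspidal support. Here we find the corresponding condition for every reductive group. It is a condition on the Galois side.

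\subsection{The nilpotent singular support condition}
Fargues--Scholze \cite{FS} attach to each irreducible smooth $k$-representation $\Pi$ of $G(E)$ a semisimple $L$-parameter $\varphi_\Pi\co W_E\to\ld G$. The stack of $L$-parameters is a local complete intersection, and its space of singular codirections at a parameter $\varphi'$ is
\begin{equation}\label{eq: sing}
\rH^0\bigl(W_E,\gd(1)\bigr),
\end{equation}
where $W_E$ acts on the coadjoint representation $\gd$ through $\varphi'$ \cite[\S VIII.2.2]{FS}. In characteristic zero all elements of \eqref{eq: sing} are nilpotent, but modulo $\ell$ they need not be.

The categorical conjecture \cite[Conjecture I.10.2]{FS} matches \emph{compact} sheaves on $\Bun_G$ with coherent complexes having \emph{nilpotent} singular support. In Zhu's version \cite{Zhu20}, arbitrary coherent complexes match finitely generated objects. Together these suggest that an irreducible representation can fail to be compact only because of a non-nilpotent element of \eqref{eq: sing}.

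We measure such elements as follows. Let $\td\subset\gd$ be the zero weight space of a maximal torus $\wh T\subset\wh G$.

\begin{defn}\label{def: banal}
For a semisimple $L$-parameter $\varphi$ over $k$, let $\cS(\varphi)$ be the set of $\xi\in\td(1)$ which are fixed by some $L$-parameter whose semisimplification is conjugate to $\varphi$. This is a finite union of linear subspaces (Lemma \ref{lem: rational}). Put $r(\varphi)=\dim\cS(\varphi)$. We call $\varphi$ \emph{banal} if $r(\varphi)=0$.
\end{defn}

Non-zero elements of $\td$ are not nilpotent. So $\varphi$ is banal whenever all singular codirections over $\varphi$ are nilpotent, for instance if $\gd(1)$ has no trivial composition factor under $\varphi$. Nilpotent singularities are allowed.

\subsection{Banal parameters}
Our first theorem confirms the prediction above, and recovers Bernstein's rules one parameter at a time. Let $G(E)^1$ be the common kernel of the absolute values of the rational characters of $G$.

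\begin{thm}\label{thm: intro banal}
Let $G$ be any connected reductive group over $E$ and let $\ell$ be any prime different from $p$. Let $\Pi$ be an irreducible smooth $k$-representation of $G(E)$ such that $\varphi_\Pi$ is banal.
\begin{enumerate}
\item $\Pi$ has a resolution by finitely generated projective representations, of length at most the $E$-rank of $G$.
\item If $\Pi$ is cuspidal, then it is supercuspidal and its restriction to $G(E)^1$ is projective.
\item The cuspidal pairs $(M,\tau)$ such that $\Pi$ is a subquotient of a normalized parabolic induction of $\tau$ form a single conjugacy class. In particular the supercuspidal support of $\Pi$ is unique and equals its cuspidal support.
\item All integral irreducible $\ol\Q_\ell$-representations of $G(E)$ whose reduction contains $\Pi$ lie in one Bernstein component.
\end{enumerate}
\end{thm}

The corresponding compactness statement on $\Bun_G$ is Corollary \ref{cor: Bun}. No construction of cuspidal representations is used, so wildly ramified groups and small $p$ are included.

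\subsection{Further results}
For the next two theorems we assume that $\ell$ is not a torsion prime for $G$ in the sense of Steinberg \cite{St75}. This holds for all $\ell$ if $G=\GL_n$. In general it holds if $\ell>5$ and $\ell\nmid|\pi_1(G_{\mathrm{der}})|$.

\subsubsection{Growth of Ext groups}
Let $\cx(\varphi)$ be the least integer $c\geq0$ such that
\[
\sum_{i\le n}\dim_k\Ext^i_{G(E)}(\Pi,\Pi')=O(n^c)
\]
for all irreducible $\Pi,\Pi'$ with parameter $\varphi$.

\begin{thm}\label{thm: intro growth}
Assume that $\ell$ is not a torsion prime for $G$. Then $\cx(\varphi)\le r(\varphi)$ for every semisimple $L$-parameter $\varphi$.

Equality holds if $G$ is quasi-split and the Fargues--Scholze correspondence over $k$ is surjective for each quasi-split centralizer $Z_G(A)$ of an elementary abelian $\ell$-subgroup $A\subset G(E)$.
\end{thm}

\begin{example}\label{ex: GLn}
The surjectivity hypothesis holds for $\GL_n$. Write $\varphi=\bigoplus\rho^{\oplus m(\rho)}$, with $\rho$ running over the irreducible $k$-representations of $W_E$. Then
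\[
\cx(\varphi)=r(\varphi)=\sum_{\mf o}\ \min_{\rho\in\mf o}m(\rho),
\]
where $\mf o$ runs over the orbits of the Tate twist $\rho\mapsto\rho(1)$. See \S\ref{ssec: examples}, which also treats unitary and odd orthogonal groups.
\end{example}

For general $G$ we do not prove surjectivity, so the converse to Theorem \ref{thm: intro banal}(1) remains conditional. Nor do we construct any part of the conjectural equivalence of categories.

\subsubsection{Which parameters are modular lifts?}
Let $\sigma$ be an automorphism of $G$ of order $\ell$ with connected fixed group $H$. Building on Treumann--Venkatesh \cite{TV}, Feng \cite{Feng} constructed a \emph{$\sigma$-dual homomorphism} $\ld H\to\ld G$ over $k$, and asked which homomorphisms arise in this way. Iterating his construction along an elementary abelian $\ell$-subgroup $A\subset G(E)$ gives
\[
\psi_A\co\ld Z_G(A)\longrightarrow\ld G.
\]
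We determine the parameters which come from these maps.

\begin{thm}\label{thm: intro lifts}
Assume that $G$ is quasi-split and that $\ell$ is not a torsion prime for $G$. Then $r(\varphi)$ is the largest rank of an elementary abelian $\ell$-subgroup $A\subset G(E)$ such that $\varphi$ is the semisimplification of a parameter factoring through $\psi_A$. The maximum is attained with $Z_G(A)$ quasi-split.
\end{thm}

Under these hypotheses, $\ell$ is therefore banal if and only if every parameter is banal. Moreover, by Theorem \ref{thm: intro banal}(4), every congruence between distinct Bernstein components takes place at a parameter lifted from some $Z_G(A)$ with $A\neq1$.

\subsection{Methods}
An element of order $\ell$ in a maximal torus $T$ is a vector in
\[
T[\ell]=X_*(T)\otimes\mu_\ell\ \subset\ X^*(\wh T)\otimes k(1)=\td(1).
\]
So in characteristic $\ell$, torsion elements of $G$ are Tate-twisted coadjoint vectors for $\wh G$. We show that the image of $\psi_A$ fixes the vectors coming from $A$. Thus modular lifts are singular points of the stack of $L$-parameters, with $A$ among their singular codirections.

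On the side of $G(E)$ we follow the block theory of finite groups. An element of the Bernstein center which vanishes on the centralizer of $A$ is a sum of transfers from proper subgroups of $A$. It follows that the growth of Ext groups is measured by the largest $A$ whose Brauer homomorphism detects the given character of the Bernstein center. Feng's compatibility of the Brauer homomorphism with excursion operators joins the two sides.

\subsection{Related work}
The essential input is \cite{Feng}. Cotner--Feng \cite{CF1,CF2} and Cotner \cite{Cot} use it in a different way: they calculate the Tate cohomology of explicit cuspidal representations in order to find their Fargues--Scholze parameters. The $\sigma$-dual homomorphisms of inner automorphisms are studied in \cite{CF2} under the name \emph{spectral endoscopy}.

Fargues--Scholze show that all singular codirections are nilpotent outside an explicit finite set of primes \cite[Proposition VIII.2.11]{FS}. Dat--Helm--Kurinczuk--Moss \cite{DHKM1} compare banal primes with the geometry of the moduli of parameters. Those results concern a prime $\ell$ as a whole, while ours concern a single parameter. For $\GL_n$, non-nilpotent elements of \eqref{eq: sing} appear as monodromy operators in work of Kurinczuk--Matringe \cite{KM21}.

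The arguments of \S\ref{sec: Brauer} adapt ideas of Brauer, Higman and Nagao on relative projectivity, of Quillen on localization, and of Chouinard and Alperin--Evens \cite{AE81} on elementary abelian subgroups; see \cite{Ben}. The passage to $p$-adic groups rests on \cite{SS97,MSo10,DHKM2}.

\subsection{Organization of the paper}
In \S\ref{sec: notation} we state the results that we quote. In \S\ref{sec: sing} we work on the Galois side and prove Theorem \ref{thm: intro lifts}. In \S\ref{sec: Brauer} we work on the side of $G(E)$. We compare the two in \S\ref{sec: comparison}, and finish the proof of Theorem \ref{thm: intro banal} in \S\ref{sec: Bernstein}.

\section{Notation}\label{sec: notation}

\subsection{Dual groups}
Fix a separable closure $E^s$ and a square root of $q$ in $\ol\Z_\ell$. We write $\ld G=\wh G(k)\rtimes W_E$. An $L$-parameter is a continuous section $W_E\to\ld G$. We write $\sim$ for $\wh G(k)$-conjugacy and $\varphi^{\sss}$ for the semisimplification.

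A Borel pair $(B,T)$ of $G_{E^s}$ identifies $X_*(T)$ with $X^*(\wh T)$. Put $k(1)=k\otimes\mu_\ell(E^s)$ and $T[\ell]=T(E^s)[\ell]$. Then $\td(1)=T[\ell]\otimes_{\F_\ell}k$. A subspace of $\td(1)$ is \emph{rational} if it equals $A\otimes k$ for a subgroup $A\subset T[\ell]$. A root $\alpha$ of $T$ gives a linear map $\alpha\co\td(1)\to k(1)$ and a root subgroup $U_{\alpha^\vee}\subset\wh G$.

\subsection{The Bernstein center}\label{ssec: center}
Representations are smooth, and over $k$ unless stated otherwise. Let $\mf Z(G)$ be the Bernstein center over $k$. For an open pro-$p$ subgroup $K\subset G(E)$, let $\sH(G(E),K)$ be the Hecke algebra. Write $z_K$ for the image in it of $z\in\mf Z(G)$, and $\mf Z_K$ for the image of $\mf Z(G)$.

By \cite[Theorem 1.2]{DHKM2}, $\mf Z_K$ is a finitely generated $k$-algebra and $\cInd_K^{G(E)}k$ is admissible over $\mf Z_K$. In particular $\sH(G(E),K)$ is a finite $\mf Z_K$-module. By the same paper, subrepresentations of finitely generated representations are finitely generated. A finitely generated admissible representation has finite length \cite[II.5]{Vig96}.

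The center acts on an irreducible $\Pi$ by a character $\omega_\Pi$. By Nakayama's lemma, every character of $\mf Z_K$ has this form. The parameter $\varphi_\Pi$ corresponds to the composite of $\omega_\Pi$ with the map $\FS_G\co\Exc(G)\to\mf Z(G)$ of \cite{FS}, where $\Exc(G)$ is the excursion algebra over $k$. We therefore also denote it by $\varphi_\omega$, where $\omega=\omega_\Pi$.

\subsection{Modular functoriality}
Let $\Phi_G$ be the Frobenius endomorphism of $\ld G$ from \cite[\S8.5]{Feng}. It has the form $(g,w)\mapsto(z_G(w)\Fr_\ell(g),w)$ with $z_G(w)$ central in $\wh G$. We use the following case of Feng's results.

\begin{thm}[Feng]\label{thm: Feng}
Let $\sigma$ be conjugation by a semisimple element $s\in G(E)$. Assume that $\sigma$ has order $\ell$ and that $H=Z_G(s)$ is connected. Choose a Borel pair $(B,T)$ with $s\in T$, and use $(B\cap H,T)$ for $H$. There is a continuous homomorphism $\psi\co\ld H\to\ld G$ over $W_E$, algebraic on $\wh H$, with the following properties.
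\begin{enumerate}
\item The restriction of $\psi$ to $\wh T$ is $t\mapsto t^\ell$.
\item We have $\psi^*\Phi_G^*=\Phi_H^*\psi^*$ on excursion algebras. For $f\in\Exc(G)$ and every $\sigma$-stable open pro-$p$ subgroup $K$,
\[
\FS_G(\Phi_G^*f)_K\big|_{H(E)}=\FS_H(\psi^*f)_{K\cap H(E)}.
\]
\item If $\Pi$ is irreducible and $\pi$ is an irreducible subquotient of the Tate cohomology of $\sigma$ on $\Pi$, then $\Phi_G\circ\varphi_\Pi\sim(\psi\circ\varphi_\pi)^{\sss}$.
\end{enumerate}
\end{thm}

The existence of $\psi$ and part (1) are \cite[Theorem 7.2.1, Corollary 7.2.3]{Feng}. Part (2) is \cite[\S8.5, Theorem 9.3.2]{Feng}: since $\sigma$ acts trivially on $\mf Z(G)$, the norm in the Treumann--Venkatesh homomorphism is the $\ell$th power map. Part (3) is \cite[Theorem 1.3.1]{Feng}.

\subsection{Resolutions from the building}\label{ssec: building}
For a facet $F$ of the reduced building, let $G_F\subset G(E)$ be its stabilizer and $\epsilon_F$ its orientation character. Then $J_F=G_F\cap G(E)^1$ is compact open, and $G_F/J_F$ is free abelian of rank at most the $E$-rank of the center.

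Let $V$ be a finitely generated representation over a commutative $\Z[1/p]$-algebra. There are open normal pro-$p$ subgroups $U_F\subset G_F$ such that $V$ has a resolution with terms
\begin{equation}\label{eq: SS}
C_i(V)=\bigoplus_{\dim F=i}\cInd_{G_F}^{G(E)}\bigl(V^{U_F}\otimes\epsilon_F\bigr).
\end{equation}
Here $F$ runs over the finitely many orbits of facets. This is due to Schneider--Stuhler \cite{SS97}, and to Meyer--Solleveld \cite[Theorem 2.4]{MSo10} for these coefficients.

\section{Singular codirections and $\sigma$-dual homomorphisms}\label{sec: sing}

\subsection{Stabilizers}
For a subgroup $A\subset T[\ell]$, let $\wh L_A\subset\wh G$ be generated by $\wh T$ and the $U_{\alpha^\vee}$ with $\alpha(A)=1$. For $\xi\in\td(1)$, let $A_\xi$ be the smallest subgroup of $T[\ell]$ with $\xi\in A_\xi\otimes k$.

\begin{lemma}\label{lem: stabilizer}
Let $\xi\in\td(1)$ and $A=A_\xi$.
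\begin{enumerate}
\item $U_{\alpha^\vee}$ fixes $\xi$ if and only if $\alpha(\xi)=0$. The reduced identity component of the stabilizer of $\xi$ in $\wh G$ is $\wh L_A$.
\item If $g\in\ld G$ fixes $\xi$, then $g=ln$, where $l\in\wh L_A(k)$ and $n$ normalizes $\wh T$ and $\wh B\cap\wh L_A$. Moreover $g$ fixes $A\otimes k$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\beta=\alpha^\vee$, and let $x_\beta$ parametrize $U_\beta$. The form $\xi$ vanishes on all root spaces. For a weight vector $Y\in\wh{\mf g}$, the difference $\Ad(x_\beta(u))Y-Y$ has a zero-weight component only if $Y$ has weight $-\beta$. For the standard vector of that weight the component is $u\,d\beta^\vee(1)$, on which $\xi$ takes the value $u\,\alpha(\xi)$. This proves the first claim.

A closed connected subgroup containing $\wh T$ is generated by $\wh T$ and the root subgroups that it contains. The kernel of $\alpha$ is rational, so $\alpha(\xi)=0$ if and only if $\alpha(A)=1$. This proves the second claim.

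(2) By (1), $g$ normalizes $\wh L_A$. Conjugacy of Borel pairs in $\wh L_A$ gives $g=ln$. By (1), $l$ fixes $A\otimes k$, so $n$ fixes $\xi$. Now $n$ acts on $\td(1)$ through an automorphism of $T[\ell]$. Its fixed space is therefore rational, and so contains $A\otimes k$.
\end{proof}

\begin{lemma}\label{lem: rational}
Let $\varphi$ be a semisimple $L$-parameter.
\begin{enumerate}
\item $\cS(\varphi)$ is a finite union of rational subspaces, and $\cS(\Phi_G\circ\varphi)=\cS(\varphi)$.
\item Suppose that $\varphi$ is obtained from a semisimple parameter $\varphi_M$ of a standard Levi subgroup $\ld M\subset\ld G$, possibly after a twist by a cocycle in $Z(\wh M)$. Then $\cS(\varphi_M)\subset\cS(\varphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (1) follows from Lemma \ref{lem: stabilizer}(2). The representation $\gd(1)$ is defined over $\F_\ell$ and the center of $\wh G$ acts trivially on it. Hence $\varphi'$ and $\Phi_G\circ\varphi'$ fix the same rational subspaces. Since $\Phi_G$ is bijective and commutes with semisimplification, (1) follows.

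For (2), the $Z(\wh M)^\circ$-invariants of $\gd$ form an $\ld M$-stable copy of $\wh{\mf m}^*$ containing $\td$, on which $Z(\wh M)$ acts trivially.
\end{proof}

\subsection{The homomorphism $\psi_A$}\label{ssec: psiA}
We call an elementary abelian $\ell$-subgroup $A\subset G(E)$ \emph{good} if it lies in a maximal torus of $G_{E^s}$ and $Z_G(A')$ is connected for all $A'\subset A$. If $\ell$ is not a torsion prime for $G$, then every $A$ is good \cite[Theorem 2.28]{St75}.

Let $A$ be good. Choose a Borel pair with $A\subset T$ and a basis $s_1,\dots,s_r$ of $A$. Put $H_i=Z_G(s_1,\dots,s_i)$ and $H=H_r$. Theorem \ref{thm: Feng} applies to each step with $H_i\neq H_{i-1}$. Let $m$ be the number of such steps, and let $\psi_A\co\ld H\to\ld G$ be the composite of the resulting homomorphisms. Its restriction to $\wh T$ is $t\mapsto t^{\ell^m}$.

\begin{prop}\label{prop: psiA}
The map $\psi_A$ has the following properties.
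\begin{enumerate}
\item It restricts to a bijection $\wh H(k)\to\wh L_A(k)$.
\item For $w\in W_E$, the element $\psi_A(1,w)$ normalizes $\wh T$. It acts on $X_*(T)$ as $w$ acts on the based root datum of $H$.
\item Its image fixes $A\otimes k\subset\td(1)$ pointwise.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The kernel on $k$-points is a closed normal subgroup of $\wh H(k)$ meeting $\wh T(k)$ trivially, so it is trivial. Let $\beta$ be a root of $\wh H$, and let $S\subset\wh T$ be the largest subtorus killed by $\beta$. Since $\psi_A(S)=S$, the image of the $\beta$-root subgroup of $\wh H$ lies in $Z_{\wh G}(S)$, whose roots are $\pm\beta$. This image is contracted by $\ell^m\beta^\vee$, so it lies in $U_\beta$. By injectivity it equals $U_\beta$. The roots of $\wh H$ are the $\alpha^\vee$ with $\alpha(A)=1$, which proves (1).

(2) The element $(1,w)\in\ld H$ normalizes $\wh T$, with the stated action on $X^*(\wh T)=X_*(T)$. Multiplication by $\ell^m$ intertwines this action with that of $\psi_A(1,w)$, so the two agree.

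(3) By (1) and Lemma \ref{lem: stabilizer}(1), $\psi_A(\wh H)$ fixes $A\otimes k$. Choose $h\in H(E^s)$ such that $\Ad(h)\circ w$ preserves $(B\cap H,T)$. By (2), $\psi_A(1,w)$ acts on $X_*(T)\otimes\mu_\ell=T[\ell]$ as $\Ad(h)\circ w$. This fixes $A$, whose elements are rational over $E$ and central in $H$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: intro lifts}}
If $\varphi\sim(\psi_A\circ\rho)^{\sss}$, then $A\otimes k\subset\cS(\varphi)$ by Proposition \ref{prop: psiA}(3). So the rank of $A$ is at most $r(\varphi)$.

Conversely, choose $\xi\in\cS(\varphi)$ such that $A=A_\xi$ has rank $r(\varphi)$. Let $\varphi'$ fix $\xi$ and have semisimplification $\varphi$. Write $\varphi'(w)=l(w)n(w)$ as in Lemma \ref{lem: stabilizer}(2). The element $n(w)$ is unique modulo $\wh T$. So the $n(w)$ define an action of $W_E$ on $X^*(\wh T)$, which is the pinned action twisted by a cocycle in the Weyl group. It has finite image and extends to the Galois group.

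In a quasi-split group every such cocycle is the type of a maximal torus \cite{Gil04,Rag04}. We may therefore choose $(B,T)$ with $T$ defined over $E$, in such a way that $w$ acts on $X_*(T)$ as $n(w)$. Since $n(w)$ fixes $A$, we have $A\subset T(E)$. Put $H=Z_G(A)$. The Galois action preserves the roots of $B\cap H$. Hence $H$ is quasi-split, and $w$ acts on its based root datum as $n(w)$.

By Proposition \ref{prop: psiA}(2), the element $n(w)\psi_A(1,w)^{-1}\in\wh G(k)$ centralizes $\wh T$, so it lies in $\wh T$. Thus $\varphi'(w)\in\wh L_A(k)\,\psi_A(1,w)$. By Proposition \ref{prop: psiA}(1), $\varphi'=\psi_A\circ\rho$ for a unique section $\rho\co W_E\to\ld H$. It is continuous because the cocycles of $\varphi'$ and of $w\mapsto\psi_A(1,w)$ are trivial on an open subgroup. \qed

\section{Brauer subgroups and Ext groups}\label{sec: Brauer}

In this section $\ell\neq p$ is arbitrary and centralizers may be disconnected.

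\subsection{The Brauer homomorphism}\label{ssec: Br}
Let $A\subset G(E)$ be an elementary abelian $\ell$-group with centralizer $C\subset G(E)$. Let $K$ be an open pro-$p$ subgroup normalized by $A$, and put $K_C=K\cap C$.

Since $\ell\ne p$, the set $\rH^1(A,K')$ is trivial for every closed $A$-stable subgroup $K'\subset K$. Hence $(G(E)/K)^A=C/K_C$, and two $A$-fixed cosets in the same $K$-orbit lie in the same $K_C$-orbit. An $A$-stable $K$-orbit has $p$-power cardinality, so it contains a fixed coset. Thus
\begin{equation}\label{eq: double cosets}
(K\backslash G(E)/K)^A=K_C\backslash C/K_C.
\end{equation}
Restriction of functions is therefore a surjection
\[
\Br_A\co\sH(G(E),K)^A\longrightarrow\sH(C,K_C).
\]
Its kernel is the sum of the images of the transfers $\Tr_{A'}^A$ for $A'\subsetneq A$. It is an algebra homomorphism, because non-trivial $A$-orbits contribute zero to a convolution sum; compare \cite[\S4]{TV}. For $z\in\mf Z(G)$, the element $z_K$ is $A$-invariant. In this way $\sH(C,K_C)$ is a finite $\mf Z_K$-algebra.

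\begin{defn}
Let $\omega$ be the character of $\mf Z(G)$ on an irreducible representation. We call $A$ a \emph{Brauer subgroup} for $\omega$ if, for some $K$ as above, $\Br_A(z_K)=0$ implies $\omega(z)=0$. Let $d(\omega)$ be the largest rank of a Brauer subgroup.
\end{defn}

The condition says that $\omega$ factors through $\mf Z_K$ and lies in the support of $\sH(C,K_C)$. The trivial group is a Brauer subgroup, and so is every subgroup of a Brauer subgroup.

\subsection{The upper bound}
A finite-dimensional module over a finite group has \emph{complexity} at most $c$ if the first $n$ terms of its minimal projective resolution have total dimension $O(n^c)$. Complexity zero means projective. The complexity is the maximum of the complexities of the restrictions to elementary abelian $\ell$-subgroups \cite{AE81}.

\begin{lemma}\label{lem: compact subgroups}
Let $\Pi$ be irreducible. Let $J\subset G(E)$ be compact open, and let $K\subset J$ be an open normal pro-$p$ subgroup. Then $\Pi^K$ has complexity at most $d(\omega_\Pi)$ over $J/K$.
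\end{lemma}

\begin{proof}
Elementary abelian $\ell$-subgroups of $J/K$ lift to $J$. So it suffices to bound the complexity of $\Pi^K$ over an elementary abelian $A\subset J$. We induct on the rank of $A$. The claim is clear if this rank is at most $d(\omega_\Pi)$.

Otherwise $A$ is not a Brauer subgroup, so there is $z$ with $\omega_\Pi(z)=1$ and $\Br_A(z_K)=0$. Then $z_K$ is a sum of transfers from proper subgroups of $A$, and it acts on $\Pi^K$ as the identity. By Higman's criterion, $\Pi^K$ is a direct summand of $\bigoplus_{A'\subsetneq A}\Ind_{A'}^A\Pi^K$. Induction of modules does not increase complexity, so the inductive hypothesis applies.
\end{proof}

\begin{prop}\label{prop: upper}
Let $\Pi$ be irreducible and $d=d(\omega_\Pi)$. For every admissible $\Pi'$,
\[
\sum_{i\le n}\dim\Ext^i_{G(E)}(\Pi,\Pi')=O(n^d).
\]
If $d=0$, then $\Pi$ has a resolution by finitely generated projectives, of length at most the $E$-rank of $G$.
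\end{prop}

\begin{proof}
Use the resolution \eqref{eq: SS}, and put $V_F=\Pi^{U_F}\otimes\epsilon_F$. We have
\[
\Ext^i_{G(E)}\bigl(\cInd_{G_F}^{G(E)}V_F,\Pi'\bigr)=\Ext^i_{G_F/U_F}\bigl(V_F,\Pi'^{U_F}\bigr).
\]
Write $G_F/J_F\cong\Z^a$. Tensoring $V_F$ with the Koszul resolution of $k$ over $k[\Z^a]$ gives a resolution of length $a$ by finite sums of copies of $\cInd_{J_F}^{G_F}V_F$. The bound thus reduces to the same bound for $\Ext^*_{J_F/U_F}(V_F,\Pi'^{U_F})$, which follows from Lemma \ref{lem: compact subgroups}.

If $d=0$, each $\cInd_{J_F}^{G(E)}V_F$ is finitely generated projective. Splicing the resolutions gives the last claim, since $a+\dim F$ is at most the $E$-rank of $G$.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{prop: lower}
Let $A$ be a Brauer subgroup for $\omega$, of rank $r\geq1$.
\begin{enumerate}
\item There are irreducible $\Pi,\Pi'$ with character $\omega$ such that $\sum_{i\le n}\dim\Ext^i_{G(E)}(\Pi,\Pi')$ is not $O(n^{r-1})$.
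\item There is an irreducible $\Pi$ with character $\omega$ which is not free over $k[A]$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $K$ as in the definition. Let $\mf m\subset\mf Z_K$ be the kernel of $\omega$, and let $\mathbf x$ be a finite sequence of generators of $\mf m$. Put $P=\cInd_{AK}^{G(E)}k$, and let $X=\Kos(\mathbf x;P)$ be the Koszul complex. The cohomology of $X$ is finitely generated, admissible over $\mf Z_K$, and killed by $\mf m$. So it has finite length, and its constituents have character $\omega$.

Let $Y=P^K=k[K\backslash G(E)/AK]$. This is a permutation $A$-module and a finite $\mf Z_K$-module. Since $\Ext^*_{G(E)}(P,-)=\rH^*(A,(-)^K)$, we have, up to a shift,
\begin{equation}\label{eq: Ext Koszul}
\Ext^*_{G(E)}(X,X)\cong\rH^*\bigl(A,\Kos(\mathbf x,\mathbf x;Y)\bigr).
\end{equation}

Let $Y(A)$ be the quotient of $Y^A$ by the transfers from proper subgroups. It is a finite $\mf Z_K$-module, with $k$-basis the $A$-fixed double cosets. Pushforward of functions $\sH(G(E),K)\to Y$ induces a $\mf Z_K$-linear map $\sH(C,K_C)\to Y(A)$. By \eqref{eq: double cosets}, its kernel is generated by the augmentation ideal of $k[A]$. That ideal is central and nilpotent, so the image has the same support as $\sH(C,K_C)$. Hence $Y(A)_{\mf m}\ne0$.

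Let $S\subset\rH^*(A,k)$ be the polynomial ring in $r$ variables generated by the Bocksteins of $\rH^1(A,\F_\ell)$, and let $Q$ be its fraction field. For $A'\subsetneq A$, the $S$-module $\rH^*(A,k[A/A'])=\rH^*(A',k)$ is torsion. Therefore
\[
\rH^*(A,Y)\otimes_SQ\cong Y(A)\otimes_k\bigl(\rH^*(A,k)\otimes_SQ\bigr).
\]
This is a finite module over the noetherian ring $\mf Z_K\otimes_kQ$, and it is non-zero at the maximal ideal $\mf m\otimes Q$. Both properties survive passage to the cone of an element of $\mf m$, by the long exact sequence and Nakayama's lemma.

It follows that \eqref{eq: Ext Koszul} is not $S$-torsion, so it contains a shifted copy of $S$. This gives (1), by d\'evissage to the finitely many constituents of $X$. In the same way $\rH^*(A,X^K)$ is not $S$-torsion. So some constituent $\Pi$ has $\Pi^K$ not free over $k[A]$. Since $\Pi^K$ is an $A$-stable direct summand of $\Pi$, this gives (2).
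\end{proof}

Representations with different characters of $\mf Z(G)$ have no extensions between them. So the two propositions give the following.

\begin{cor}\label{cor: cx}
If $\varphi$ is the parameter of some irreducible representation, then $\cx(\varphi)=\max\{d(\omega):\varphi_\omega\sim\varphi\}$.
\end{cor}

\section{Comparison of the two sides}\label{sec: comparison}

\subsection{Good subgroups}

\begin{prop}\label{prop: comparison}
Let $A\subset G(E)$ be good, and let $H$ and $m$ be as in \S\ref{ssec: psiA}.
\begin{enumerate}
\item If $A$ is a Brauer subgroup for $\omega$, there is an irreducible representation $\pi$ of $H(E)$ with
\begin{equation}\label{eq: lift}
\Phi_G^m\circ\varphi_\omega\sim(\psi_A\circ\varphi_\pi)^{\sss}.
\end{equation}
In particular $A\otimes k\subset\cS(\varphi_\omega)$.
\item For every irreducible representation $\pi$ of $H(E)$, there is a character $\omega$ which satisfies \eqref{eq: lift} and has $A$ as a Brauer subgroup.
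\end{enumerate}
\end{prop}

\begin{proof}
Let $K$ be an open pro-$p$ subgroup normalized by $A$, and put $K_H=K\cap H(E)$. Applying Theorem \ref{thm: Feng}(2) $m$ times gives
\[
\Br_A\bigl(\FS_G((\Phi_G^*)^mf)_K\bigr)=\FS_H(\psi_A^*f)_{K_H},\qquad f\in\Exc(G).
\]
So \eqref{eq: lift} holds whenever $\pi^{K_H}\ne0$ and each $\Br_A(z_K)$ acts on $\pi^{K_H}$ by $\omega(z)$.

In (1), for suitable $K$ the quotient of $\sH(H(E),K_H)$ by the kernel of $\omega$ is a non-zero finite-dimensional algebra. Any of its simple modules is $\pi^{K_H}$ for an irreducible $\pi$. The last claim of (1) follows from Proposition \ref{prop: psiA}(3) and Lemma \ref{lem: rational}(1).

In (2), choose $K$ with $\pi^{K_H}\neq0$. The elements $\Br_A(z_K)$ are central, so they act on $\pi^{K_H}$ by scalars. These scalars define a character $\omega$ of $\mf Z_K$, which belongs to an irreducible representation by \S\ref{ssec: center}.
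\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: intro growth}]
Every $A$ is good, so $d(\omega)\le r(\varphi_\omega)$ by Proposition \ref{prop: comparison}(1). The inequality follows from Corollary \ref{cor: cx}.

Now assume the further hypotheses. By Theorem \ref{thm: intro lifts}, $\varphi\sim(\psi_A\circ\rho)^{\sss}$, where $A$ has rank $r(\varphi)$ and $H$ is quasi-split. Choose $\pi$ with $\varphi_\pi\sim\Phi_H^m\circ\rho^{\sss}$. By the first assertion of Theorem \ref{thm: Feng}(2), $(\psi_A\circ\varphi_\pi)^{\sss}\sim\Phi_G^m\circ\varphi$. Proposition \ref{prop: comparison}(2) then gives $\omega$ with $\varphi_\omega\sim\varphi$ and $d(\omega)\geq r(\varphi)$.
\end{proof}

\subsection{Arbitrary primes}
To detect whether $d(\omega)$ vanishes, no hypothesis on $\ell$ is needed.

\begin{prop}\label{prop: all primes}
If $\varphi_\omega$ is banal, then $d(\omega)=0$.
\end{prop}

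\begin{proof}
Suppose that $d(\omega)>0$. Then $\omega$ has a Brauer subgroup $\langle s\rangle$ of order $\ell$. Choose a Borel pair with $s\in T$. We show that the non-zero vector $s\in\td(1)$ lies in $\cS(\varphi_\omega)$. If $s$ is central, then $\langle s\rangle$ is good and Proposition \ref{prop: comparison}(1) applies. So assume that $s$ is not central.

By Proposition \ref{prop: lower}(2), some irreducible $\Pi$ with character $\omega$ has non-zero Tate cohomology for $\langle s\rangle$. Choose a $z$-extension $1\to Z\to G'\to G\to1$. Thus $G'_{\mathrm{der}}$ is simply connected and $G'(E)\to G(E)$ is surjective. A lift $s'\in G'(E)$ of $s$ is semisimple. Conjugation by $s'$ has order $\ell$, and $H'=Z_{G'}(s')$ is connected by Steinberg's theorem.

Dually we have $1\to\wh G\to\wh{G'}\to\wh Z\to1$. The inflation of $\Pi$ to $G'(E)$ has parameter $\varphi_\omega$, viewed in $\ld G'$ \cite[Theorem IX.6.1]{FS}. Put $\varphi=\Phi_G\circ\varphi_\omega$. Theorem \ref{thm: Feng}(3) gives a parameter $\varphi'$ which factors through $\psi\co\ld H'\to\ld G'$ and whose semisimplification is $\wh{G'}$-conjugate to $\varphi$.

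The group $\ld G'$ normalizes $\wh G$, so it acts on $\gd(1)$. Let $T'\subset G'$ be the preimage of $T$. The proof of Proposition \ref{prop: psiA}(1) shows that $\psi(\wh{H'})$ is generated by $\wh{T'}$ and the $U_{\alpha^\vee}$ with $\alpha(s)=1$. These all fix $s$. As in the rest of that proof, $\psi(1,w)$ acts on $X_*(T')$, and hence on $T[\ell]$, as $\Ad(h)\circ w$ for some $h\in H'(E^s)$. This fixes $s$ as well. So $\varphi'$ fixes $s$.

It remains to move $\varphi'$ into $\ld G$. We may conjugate $\varphi'$ by $Z(\wh{G'})$ without changing its action on $\gd(1)$. The class of $\varphi'$ in $\rH^1(W_E,\wh Z)$ is that of $\varphi$, which is trivial. Since $Z(\wh{G'})\to\wh Z$ is surjective, we may assume that $\varphi'$ lands in $\ld G$. Since $\wh{G'}=\wh G\cdot Z(\wh{G'})$, a further central conjugation, which keeps $\varphi'$ in $\ld G$, makes $\varphi'^{\,\sss}$ conjugate to $\varphi$ under $\wh G$. Hence $s\in\cS(\varphi)=\cS(\varphi_\omega)$.
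\end{proof}

Propositions \ref{prop: all primes} and \ref{prop: upper} prove Theorem \ref{thm: intro banal}(1).

\begin{cor}\label{cor: Bun}
Let $i_b$ be the inclusion of the stratum of $\Bun_G$ indexed by $b\in B(G)$, and let $\Pi$ be an irreducible representation of $G_b(E)$. If the parameter of $i_{b!}\Pi$ is banal, then $i_{b!}\Pi$ is a compact object of $D(\Bun_G;k)$.
\end{cor}

\begin{proof}
This parameter is obtained from $\varphi_\Pi$ as in Lemma \ref{lem: rational}(2), by \cite[Theorem IX.7.2]{FS}. So $\varphi_\Pi$ is banal, and $\Pi$ is compact in the derived category of $G_b(E)$. Now apply the compactness criterion \cite[Theorem V.4.1]{FS}.
\end{proof}

\subsection{Examples}\label{ssec: examples}
Surjectivity of the Fargues--Scholze correspondence over $\ol\Q_\ell$ implies surjectivity over $k$. Indeed, a parameter over $k$ lifts to $\ol\Z_\ell$ by flatness of the space of parameters \cite[Theorem VIII.1.3]{FS}. Take a representation attached to the semisimplified lift. Its cuspidal support has bounded parameter, hence integral central character, so the representation is integral. Any constituent of its reduction has the required parameter.

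For $G=\GL_n$, each $Z_G(A)$ is a product of Weil restrictions of general linear groups. So the hypothesis of Theorem \ref{thm: intro growth} holds by \cite[\S IX.6, Theorem IX.7.4]{FS}.

Let $G$ be a quasi-split unitary group, or let $G=\SO_{2n+1}$ with $\ell$ odd. Then $Z_G(A)$ is a product of Weil restrictions of general linear, unitary and odd orthogonal groups. For $p$-adic $E$, the Fargues--Scholze correspondence for these groups is the semisimplification of the one given by the endoscopic classification \cite[Theorem II]{DvHKZ}. So $\cx(\varphi)=r(\varphi)$ in these cases too.

We now verify the formula for $r(\varphi)$ in Example \ref{ex: GLn}. Suppose that $\varphi'$ fixes a diagonal matrix $\xi$. The cyclotomic character permutes the non-zero eigenvalues of $\xi$, multiplying them by elements of $\F_\ell^\times$. So the rank of $A_\xi$ is at most the number of orbits of non-zero eigenvalues. Each orbit cuts out a summand of $\varphi'$ which is isomorphic to its Tate twist. The constituents of this summand therefore include a full orbit $\mf o$. This gives the upper bound.

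Conversely, each $\bigoplus_{\rho\in\mf o}\rho$ is induced from $E(\mu_\ell)$. So it fixes a non-zero diagonal matrix, which acts by scalars on the summands of the induction. Taking direct sums gives the lower bound.

\section{Bernstein theory at banal parameters}\label{sec: Bernstein}

\subsection{Cuspidal representations}

\begin{proof}[Proof of Theorem \ref{thm: intro banal}(2)]
Put $\Gamma=G(E)^1$. By Proposition \ref{prop: all primes} and Lemma \ref{lem: compact subgroups}, the terms of \eqref{eq: SS} are finitely generated projective over $\Gamma$. Choose a resolution $0\to P_n\to\dots\to P_0\to\Pi$ by such $\Gamma$-representations, with $n$ minimal. Suppose that $n>0$.

Let $\sH=C_c^\infty(\Gamma,k)$ and $P^*=\Hom_\Gamma(P,\sH)$, with $\Gamma$ acting on $P^*$ by right translation. This is a duality on finitely generated projectives. Let $D$ be the cokernel of $P_{n-1}^*\to P_n^*$. Then $D\ne0$, since otherwise $P_n\to P_{n-1}$ would split and $n$ would not be minimal. On the other hand
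\begin{equation}\label{eq: no maps}
\Hom_\Gamma(D,\sH)=\ker(P_n\to P_{n-1})=0.
\end{equation}

We claim that $D$ is cuspidal. Let $R$ be the intersection of $\Gamma$ with a proper parabolic subgroup of $G(E)$, and let $N$ be the unipotent radical of that parabolic. The right $N$-coinvariants of $\sH$ are $C_c^\infty(\Gamma/N)=\Ind_R^\Gamma C_c^\infty(R/N)$. Hence
\[
(P_\bullet^*)_N\cong\Hom_{R/N}\bigl((P_\bullet)_N,\,C_c^\infty(R/N)\bigr).
\]
The complex $(P_\bullet)_N$ is exact because $\Pi$ is cuspidal. Its terms are projective, because the Jacquet functor has an exact right adjoint. So it is contractible, and $D_N=0$.

By Harish-Chandra's criterion \cite[II.2.7]{Vig96}, the matrix coefficients of $D$ have compact support in $\Gamma$. They give a non-zero map $D\to\sH$, which contradicts \eqref{eq: no maps}. Thus $n=0$ and $\Pi|_\Gamma$ is projective.

Suppose that $\Pi$ were a subquotient of a proper parabolic induction. By projectivity it would embed $\Gamma$-equivariantly in that induction. Frobenius reciprocity would then give $\Pi$ a non-zero Jacquet module. So $\Pi$ is supercuspidal.
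\end{proof}

\subsection{Supercuspidal support}

\begin{proof}[Proof of Theorem \ref{thm: intro banal}(3)]
Let $(M_1,\tau_1)$ be a cuspidal pair such that $\Pi$ is a subquotient of $i_{P_1}^G\tau_1$. By \cite[Corollary IX.7.3]{FS} and Lemma \ref{lem: rational}(2), $\varphi_{\tau_1}$ is banal. So $\tau_1$ is supercuspidal by part (2).

Fix one such pair $(M,\tau)$ for which $\Pi$ embeds in $i_P^G\tau$. Then $\tau$ is a quotient of the Jacquet module $r_P\Pi$, hence a subquotient of $r_Pi_{P_1}^G\tau_1$. By the geometric lemma \cite[II.2]{Vig96}, there is $w\in G(E)$ with ${}^wM_1\subset M$ such that $\tau$ is a subquotient of a parabolic induction of ${}^w\tau_1$ to $M$. Since $\tau$ is supercuspidal, ${}^wM_1=M$ and ${}^w\tau_1\cong\tau$.
\end{proof}

\subsection{Congruences}

\begin{proof}[Proof of Theorem \ref{thm: intro banal}(4)]
Let $\pi_1,\pi_2$ be integral irreducible $\ol\Q_\ell$-representations whose reductions contain $\Pi$. Their cuspidal supports $(M_i,\sigma_i)$ are integral \cite[Corollary 1.6]{DHKM2}. By the Brauer--Nesbitt principle \cite[II.5]{Vig96}, $\Pi$ is a subquotient of a parabolic induction of some constituent $\tau_i$ of the reduction of $\sigma_i$. Each $\tau_i$ is cuspidal. By part (3) we may conjugate so that $M_1=M_2=M$ and $\tau_1\cong\tau_2$.

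Choose finitely generated admissible lattices $L_i\subset\sigma_i$ over the ring of integers $\cO$ of a finite extension of $\Q_\ell$. Put $\Gamma=M(E)^1$ and $\ol L_i=L_i\otimes_\cO k$. Excursion operators are defined integrally and act on $L_i$ by scalars. So all constituents of $\ol L_i$ are cuspidal with the banal parameter $\varphi_{\tau_1}$. By part (2) they are projective over $\Gamma$. Hence
\begin{equation}\label{eq: mod ell Hom}
\Hom_\Gamma(\ol L_1,\ol L_2)\ne0,\qquad\Ext^1_\Gamma(\ol L_1,\ol L_2)=0.
\end{equation}

By \S\ref{ssec: building}, $L_1$ has a resolution $P_\bullet$ by finitely generated projective smooth $\cO[\Gamma]$-modules. The complex $\Hom_\Gamma(P_\bullet,L_2)$ consists of finite free $\cO$-modules, and its base change to $k$ computes $\Ext^*_\Gamma(\ol L_1,\ol L_2)$. By \eqref{eq: mod ell Hom} and Nakayama's lemma, its $\rH^1$ vanishes. Therefore $\Hom_\Gamma(L_1,L_2)\otimes_\cO k=\Hom_\Gamma(\ol L_1,\ol L_2)$, which is non-zero.

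So $\sigma_1$ and $\sigma_2$ have a common constituent on $M(E)^1$, and hence differ by an unramified character. Thus $\pi_1$ and $\pi_2$ lie in the same Bernstein component.
\end{proof}

\end{document}
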